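\documentclass[12pt, leqno]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks, linkcolor=black, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ch{\operatorname{ch}}
\newcommand\loc{{\rm loc}}
\newcommand\se{{\rm se}}

\title{Uniform Sobolev inequalities and unique continuation
for elliptic operators with multiple characteristics
\footnotetext[1]{{\it Mathematics Subject Classification:}
Primary: 35B60; Secondary: 35J30, 35E20, 42B37, 47F05.}
\footnotetext[2]{{\it Key words:} Unique continuation, uniform Sobolev inequality,
critical potential, multiple characteristics, embedded eigenvalue.}}
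\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P(D)$ be a constant coefficient elliptic operator of order $m$ on $\R^n$, $n>m$.
We prove unique continuation across strictly convex hypersurfaces for the inequality
$|P(D)u|\le |Vu|$ with $V$ in the scaling critical space $L^{n/m}_\loc$. No condition is placed on
the curvature of the level sets of $P$ or on the multiplicity of its complex zeros.
The uniform Sobolev inequality, which is the usual route to such theorems, is false in this
generality, and we replace it by an inequality valid for all elliptic operators.
Next we show that the exponent $n/m$ cannot be lowered for any real homogeneous $P$.
Finally we determine the positive homogeneous $P$ for which $P(D)+V$ has no positive eigenvalue
whenever $V\in L^{n/m}$ has compact support.
\end{abstract}

\tableofcontents

\section{Introduction}

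This paper is about unique continuation for Schr\"odinger type operators $P(D)+V$ of arbitrary order
with critical potentials, and about the uniform Sobolev inequalities that were introduced
to prove it. We first recall the problem and what is known about it, and then describe the results.

Let $D=-i(\partial_1,\ldots,\partial_n)$, $n\ge2$, and let $P$ be a polynomial of degree $m\ge 1$ with
complex coefficients. We always assume that $P$ is elliptic, that is, its principal part
$P_m$ has no zeros in $\R^n\setminus\{0\}$. The object of study is the differential inequality
\begin{equation}\label{e1.1}
|P(D)u|\le |Vu|.
\end{equation}
The natural dilation $V\mapsto t^mV(t\,\cdot)$ preserves the $L^{n/m}$ norm. So for $n>m$ one hopes to
prove uniqueness theorems for \eqref{e1.1} with $V\in L^{n/m}_\loc$.

For the Laplacian this was achieved by Jerison and Kenig \cite{JK}. Kenig, Ruiz and Sogge \cite{KRS}
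obtained uniqueness theorems for second order operators from the uniform Sobolev inequality, a special case of which reads
\begin{equation}\label{e1.2}
\|u\|_q\le C\|(P(D)-z)u\|_p,\qquad z\in\C,\quad \frac1p-\frac1q=\frac mn ,
\end{equation}
with $m=2$ and suitable $p$. Sikora, Yan and Yao \cite{SYY} extended \eqref{e1.2} to real homogeneous
elliptic polynomials of any order $m<n$ such that
\begin{equation}\label{e1.3}
\text{the hypersurface $\{|P(\xi)|=1\}$ has nowhere vanishing Gaussian curvature.}
\end{equation}
They applied it to the spectral theory of $P(D)+V$ with small $V\in L^{n/m}$, and in
\cite[Remark 5.4]{SYY} they asked about the absence of positive eigenvalues for higher order operators.

Unique continuation involves the complex zeros of $P$ as well as the real ones. When $V$ is bounded
their multiplicity is no obstacle to uniqueness across convex hypersurfaces, by the work of
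Nirenberg \cite{Ni}; see also Goorjian \cite{Go}. At the critical exponent, all results known to us
restrict the complex zeros. Powers of the Laplacian are treated by {\L}aba \cite{La},
and their Carleman inequalities with linear weights are studied in \cite{KU, JKL}. Wolff \cite{Wo} treated
operators with simple complex characteristics. Wang \cite{Wa} proved Carleman inequalities with the
Sobolev gap $1/p-1/q$, and hence unique continuation with optimal potentials, for a class of real
higher order operators. He also showed that for general operators with simple or double characteristics
Carleman inequalities hold only with smaller gaps.

Our main result is that at the critical exponent no hypothesis beyond ellipticity is needed.
The following statement is contained in Theorems \ref{th4.3} and \ref{th4.4} below.

\medskip\noindent
{\bf Main theorem.} {\it Let $P$ be any elliptic polynomial of degree $m<n$, let $V\in L^{n/m}_\loc(\Omega)$,
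and let $u\in L^{2n/(n-m)}_\loc(\Omega)$ satisfy \eqref{e1.1} in an open set $\Omega\subset\R^n$.
\begin{itemize}
\item[(1)] If $u$ vanishes outside a strictly convex hypersurface near one of its points, then $u$
vanishes in a full neighbourhood of that point. In particular, if $u$ has compact support then $u=0$.
\item[(2)] If $\Omega=\R^n$, $V\in L^{n/m}(\R^n)$ and $e^{a|x|}u\in L^{2n/(n-m)}(\R^n)$ for all $a>0$, then $u=0$.
\end{itemize}}

\medskip\noindent
Part (1) also holds with $V\in L^r_\loc$, $r>1$, when $m=n$, and with $V\in L^1_\loc$ when $m>n$.

The exponent $n/m$ is optimal for each individual real homogeneous operator. In Theorem \ref{th5.2} we construct,
for every such $P$, a nonzero $u\in C_c^\infty(\R^n)$ with
\begin{equation}\label{e1.4}
(P(D)+V)u=0,\qquad V\in L^s(\R^n)\ \text{ for all } s<n/m .
\end{equation}
For the Laplacian, compactly supported solutions with subcritical potentials were found by Kenig and Nadirashvili \cite{KN}
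and by Koch and Tataru \cite{KT}.

The main theorem cannot be reached through \eqref{e1.2}. In Proposition \ref{prop3.1} we show that if
$m\ge4$ is even and $n>m^2/(m-2)$, then for some real homogeneous elliptic $P$ inequality \eqref{e1.2} fails for
every pair $(p,q)$. Thus \eqref{e1.3} cannot simply be omitted from \cite{SYY}. What survives for all $P$
is an inequality in which the weight is strengthened in one direction. For $p=2n/(n+m)$, every unit vector $\nu$ and $|k|$ large,
\begin{equation}\label{e1.5}
\|e^{k\cdot x}u\|_{p'}\le C\Big(\frac{|k|}{\rho}\Big)^m
\big\|e^{k\cdot x+\rho|\nu\cdot x-b|}P(D)u\big\|_p,\qquad 0<\rho\le|k|,\quad b\in\R,
\end{equation}
see Theorem \ref{th3.2}.

The proof of the main theorem uses two known tools. The first is Malgrange's division inequality \cite{Ma}, which gives \eqref{e1.5}. The second is
Wolff's lemma \cite{Wo} on the concentration of exponentially weighted measures on convex sets, and the way
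we apply it follows Wolff's scheme. The new observation is that these two tools match exactly.
If the measure $|e^{k\cdot x}P(D)u|^pdx$ is concentrated on a convex set $E$, we take for $\nu$ the direction in which $E$ is thinnest.
The loss in \eqref{e1.5} is then at most $C(1+|k|^n|E|)^{m/n}$, and $m/n$ is precisely the power that Wolff's lemma
can absorb for a potential in $L^{n/m}$. No oscillatory integrals appear, so neither curvature nor multiplicity plays a role.

As an application we answer the question of \cite{SYY} for compactly supported critical potentials.
Let $P$ be homogeneous and positive away from the origin. By Theorem \ref{th6.1}, the operator $P(D)+V$ is free of positive eigenvalues for all
such $V$ if and only if $P$ is not a power of a polynomial of lower degree. We also prove that $P(D)+V$ is
solvable on every bounded open set, however large $V\in L^{n/m}$ may be.

We do not treat nonconvex hypersurfaces, solutions supported in a half-space without decay, or
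derivatives of $u$ on the right side of \eqref{e1.1}. For special operators the papers cited above give more in
these directions. We also leave open whether \eqref{e1.2} holds for all elliptic $P$ when $m<n\le m^2/(m-2)$.

Section \ref{sec2} fixes notation and states the results that we quote. Section \ref{sec3} deals with
\eqref{e1.2} and \eqref{e1.5}. The main theorem is proved in Section \ref{sec4}, and the example \eqref{e1.4} is
constructed in Section \ref{sec5}. Section \ref{sec6} contains the applications.
The letters $c$ and $C$ stand for positive constants whose values may change from line to line.

\section{Preliminaries}\label{sec2}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^n)$, $p'$ for the conjugate exponent, $|E|$ for Lebesgue measure and
$\ch E$ for the convex hull. The Fourier transform is $\widehat g(\zeta)=\int e^{-ix\cdot\zeta}g(x)\,dx$.
Let $L^p_\se$ be the space of functions $g$ with $e^{a|x|}g\in L^p(\R^n)$ for all $a>0$.
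For such $g$ the function $\widehat g$ is entire, and $\widehat g(\cdot+ik)$ is the Fourier transform of $e^{k\cdot x}g$.

\subsection{Exponents and solutions}

We call $r\in[1,\infty)$ {\it admissible} if $r\ge n/m$, and $r>1$ in the case $m=n$. For such $r$ we always define $p\in[1,2)$ by
\[
\frac1p-\frac1{p'}=\frac1r .
\]
The main case is $m<n$ and $r=n/m$, where $p=2n/(n+m)$ and $p'=2n/(n-m)$.
The Sobolev embedding $H^{m/2}\subset L^{p'}$, its dual, and scaling give for all $M>0$
\begin{align}
\|g\|_{p'}&\le CM^{\frac n{2r}-\frac m2}\big\|(M+|\xi|)^{m/2}\,\widehat g\big\|_2,\label{e2.1}\\
\big\|(M+|\xi|)^{-m/2}\,\widehat g\big\|_2&\le CM^{\frac n{2r}-\frac m2}\|g\|_p.\label{e2.2}
\end{align}

Let $V\in L^r_\loc(\Omega)$. A {\it solution} of \eqref{e1.1} in $\Omega$ is a function $u\in L^{p'}_\loc(\Omega)$ such that
the distribution $P(D)u$ is a function satisfying \eqref{e1.1} almost everywhere. This includes the $W^{m,p}_\loc$
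solutions of \eqref{e1.1} and the $H^{m/2}_\loc$ solutions of $(P(D)+V)u=0$. By H\"older's inequality
$P(D)u\in L^p_\loc$. An elliptic operator has a parametrix whose derivatives of order less than $m$ are locally integrable,
so $u\in W^{m-1,p}_\loc$. Therefore
\begin{equation}\label{e2.3}
P(D)(\chi u)\in L^p(\R^n)\qquad\text{for all }\chi\in C_c^\infty(\Omega).
\end{equation}

\subsection{Division by polynomials}

The following inequality is due to Malgrange \cite{Ma}; see also \cite[Section 7.3]{H1}.

\begin{lemma}\label{le2.1}
Let $G$ be an entire function on $\C$ and let $q$ be a polynomial of degree $m$ with leading coefficient $a$. Then for all $\rho>0$
\[
\max\big(|a|\rho^m,\,|q(0)|\big)\,|G(0)|\le\frac1{2\pi}\int_0^{2\pi}|(qG)(\rho e^{i\theta})|\,d\theta .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\rho=1$. The polynomial $q^*(\tau)=\tau^m\overline{q(1/\bar\tau)}$ satisfies $q^*(0)=\bar a$ and
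$|q^*|=|q|$ on the unit circle. Apply the mean value property to $q^*G$ and to $qG$.
\end{proof}

We also need two classical theorems. Part (i) below is \cite[Theorem 7.3.2]{H1}, and part (ii) is the Paley--Wiener theorem
for tube domains \cite[Chapter III, Section 2]{SW}.

\begin{proposition}\label{prop2.2}
{\rm (i)} Let $f$ be a distribution with compact support. The equation $P(D)u=f$ has a compactly supported solution
if and only if $\widehat f/P$ is entire. In that case $\ch\supp u=\ch\supp f$.

{\rm (ii)} If $F$ is entire on $\C^n$ and $\sup_{|k|\le a}\|F(\cdot+ik)\|_2<\infty$ for every $a>0$, then
$F=\widehat u$ for some $u\in L^2_\se$.
\end{proposition}

\subsection{Wolff's lemma}

For a convex body $E$ and $T\ge0$ let $(1+T)E$ be its dilate about its barycentre. The next statement is
\cite[Lemma 1]{Wo}. A recent use of it for the Laplacian can be found in \cite{CET}.

\begin{lemma}\label{le2.3}
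There is a constant $C_0=C_0(n)$ with the following property. Let $\mu$ be a nonzero finite positive measure on $\R^n$ with
\[
\lim_{T\to\infty}T^{-1}\log\mu\{|x|\ge T\}=-\infty,
\]
and put $d\mu_y=e^{y\cdot x}d\mu$ for $y\in\R^n$. For every convex body $\mathcal B\subset\R^n$ there are points $y_j\in\mathcal B$
and pairwise disjoint convex bodies $E_j$ such that
\begin{equation}\label{e2.4}
\mu_{y_j}\big(\R^n\setminus(1+T)E_j\big)\le\tfrac12e^{-T/C_0}\mu_{y_j}(\R^n)\qquad\text{for all }T\ge0
\end{equation}
and
\begin{equation}\label{e2.5}
\sum_j|E_j|^{-1}\ge C_0^{-1}|\mathcal B| .
\end{equation}
\end{lemma}

The {\it width} $w(E)$ of a convex body is the least distance between two parallel hyperplanes enclosing it.
By John's ellipsoid theorem $E$ contains a ball of radius $c_nw(E)$. Hence
\begin{equation}\label{e2.6}
w(E)^n\le C|E| .
\end{equation}

\section{Uniform Sobolev inequalities without curvature}\label{sec3}

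We first show by a Knapp type example that \eqref{e1.2} may fail when \eqref{e1.3} is dropped. The level set in the example
is tangent to a hyperplane along a whole sphere.

\begin{proposition}\label{prop3.1}
Let $m\ge4$ be even, write $\xi=(\xi',\xi_n)$ and put
\[
P(\xi)=(|\xi'|^2-\xi_n^2)^{m/2}+2\xi_n^m .
\]
Then $P$ is elliptic. If $1\le p,q\le\infty$ and $\|u\|_q\le C\|(P(D)-z)u\|_p$ for all Schwartz functions $u$ and all
$z=2\pm i\delta$, $0<\delta<1$, then
\[
\frac1p-\frac1q\ge1-\frac2m .
\]
In particular \eqref{e1.2} fails for every $(p,q)$ if $n>m^2/(m-2)$.
\end{proposition}

\begin{proof}
The first term of $P$ is at least $-\xi_n^m$, and it equals $|\xi'|^m$ when $\xi_n=0$. So $P>0$ away from the origin.

Choose $0\le\phi\in C_c^\infty(-3,3)$ with $\phi=1$ on $[-2,2]$, and define $f$ and $g$ by
\[
\widehat f(\xi)=\phi(|\xi'|)\,\phi\Big(\frac{\xi_n-1}{\delta}\Big),\qquad
\widehat g(\xi)=\frac{\delta}{(P(\xi)-2)^2+\delta^2}\,\widehat f(\xi).
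\]
Since $2ig=(P(D)-2-i\delta)^{-1}f-(P(D)-2+i\delta)^{-1}f$, the hypothesis gives
$\|g\|_q\le C\|f\|_p\le C\delta^{1-1/p}$.

On the set where $|\xi_n-1|\le\delta$ and $||\xi'|-1|\le\delta^{2/m}$ we have $|P-2|\le C\delta$, and so
$\widehat g\ge c/\delta$. This set has measure at least $c\delta^{1+2/m}$. If $|x'|\le c$ and $|x_n|\le c/\delta$, then
$|x\cdot\xi-x_n|\le1$ on $\supp\widehat g$. As $\widehat g\ge0$, we get $|g(x)|\ge c\delta^{2/m}$ for these $x$.
Thus $\|g\|_q\ge c\delta^{2/m-1/q}$, and we conclude by letting $\delta\to0$.
\end{proof}

The next theorem is the substitute for \eqref{e1.2} that we shall use. Its constant depends on $P$ only through the principal part.

\begin{theorem}\label{th3.2}
Let $P(\xi)=P_m(\xi)+\sum_{|\alpha|<m}a_\alpha\xi^\alpha$ be elliptic and let $r$ be admissible. Suppose that $f\in L^p_\se$ and
that $\widehat f/P$ is entire. Then $\widehat f/P=\widehat u$ for some $u\in L^{p'}_\se$, and
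\begin{equation}\label{e3.1}
\|e^{k\cdot x}u\|_{p'}\le CM^{n/r}\rho^{-m}\big\|e^{k\cdot x+\rho|\nu\cdot x-b|}f\big\|_p
\end{equation}
for all unit vectors $\nu\in\R^n$, all $b\in\R$, and all $k\in\R^n$, $\rho$, $M$ such that
\begin{equation}\label{e3.2}
0<\rho\le M,\qquad |k|\le M,\qquad |a_\alpha|\le M^{m-|\alpha|}.
\end{equation}
Here $C$ depends only on $n$, $r$ and $P_m$. In particular \eqref{e3.1} holds whenever $u\in L^{p'}_\se$ and $f=P(D)u\in L^p_\se$.
\end{theorem}

\begin{proof}
Put $F=\widehat f/P$. For $\xi\in\R^n$ we apply Lemma \ref{le2.1} to
\[
G(\tau)=e^{i\tau b}F(\xi+ik+\tau\nu),\qquad q(\tau)=P(\xi+ik+\tau\nu).
\]
The leading coefficient of $q$ is $P_m(\nu)$, and $|P_m(\nu)|\ge c$ by ellipticity. By \eqref{e3.2},
\[
|q(0)-P_m(\xi)|\le CM(M+|\xi|)^{m-1}.
\]
Hence $|q(0)|\ge c(M+|\xi|)^m$ when $|\xi|\ge C_1M$, for a suitable constant $C_1$. Treating $|\xi|\ge C_1M$ and $|\xi|<C_1M$ separately,
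we obtain for all $\xi$
\[
\max\big(|P_m(\nu)|\rho^m,\,|q(0)|\big)\ge c\,(\rho/M)^m(M+|\xi|)^m .
\]
Next,
\[
(qG)(\rho e^{i\theta})=\widehat{f_\theta}(\xi),\qquad\text{where}\quad
f_\theta(x)=\exp\big(k\cdot x-i\rho e^{i\theta}(\nu\cdot x-b)\big)f(x).
\]
So Lemma \ref{le2.1} yields
\[
(M+|\xi|)^{m/2}|F(\xi+ik)|\le C\Big(\frac M\rho\Big)^m\int_0^{2\pi}(M+|\xi|)^{-m/2}|\widehat{f_\theta}(\xi)|\,d\theta .
\]
We have $|f_\theta|\le e^{k\cdot x+\rho|\nu\cdot x-b|}|f|$. By Minkowski's inequality and \eqref{e2.2},
\begin{equation}\label{e3.3}
\big\|(M+|\xi|)^{m/2}F(\cdot+ik)\big\|_2\le C\Big(\frac M\rho\Big)^mM^{\frac n{2r}-\frac m2}
\big\|e^{k\cdot x+\rho|\nu\cdot x-b|}f\big\|_p .
\end{equation}
Since $M$ may be taken arbitrarily large, Proposition \ref{prop2.2}(ii) shows that $F=\widehat u$ with $u\in L^2_\se$.
Now \eqref{e3.1} follows from \eqref{e3.3} and \eqref{e2.1} with $g=e^{k\cdot x}u$. As $k$ is arbitrary, $u\in L^{p'}_\se$.
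\end{proof}

Taking $r=n/m$ and $M=|k|$ gives \eqref{e1.5}. Taking $k=0$, $\rho=1/w$ and $M=|z|^{1/m}+1/w$ gives the following form of \eqref{e1.2}.

\begin{coro}\label{coro3.3}
Let $P$ be homogeneous and elliptic of degree $m<n$, and let $p=2n/(n+m)$. If $u\in C_c^\infty(\R^n)$ is supported
between two parallel hyperplanes at distance $w$, then
\[
\|u\|_{p'}\le C\big(1+w|z|^{1/m}\big)^m\|(P(D)-z)u\|_p,\qquad z\in\C .
\]
\end{coro}

\section{Unique continuation for Schr\"odinger operators $P(D)+V$}\label{sec4}

Throughout this section $P$ is an arbitrary elliptic polynomial and $r$ is admissible. All three theorems below rest on the following
proposition. It says that if the weighted mass of $P(D)u$ moves into a set $G$ for an open set of directions, then the potential
cannot be small on $G$.

\begin{proposition}\label{prop4.1}
Let $u\in L^{p'}_\se$ and $0\ne f=P(D)u\in L^p_\se$. Assume that either $r=n/m$, or $\supp f\subset\{|x|\le R\}$ for some $R>0$.
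Let $|\omega_0|=1$, $0<\varepsilon\le1/2$, and let $G\subset\R^n$ be a measurable set on which $|f|\le|Vu|$ almost everywhere.
Suppose that for all large $t$
\begin{equation}\label{e4.1}
\int_Ge^{pt\omega\cdot x}|f|^p\,dx\ge\frac34\int_{\R^n}e^{pt\omega\cdot x}|f|^p\,dx
\qquad\text{whenever }|\omega-\omega_0|\le\varepsilon .
\end{equation}
Then
\begin{equation}\label{e4.2}
\int_G|V|^r\,dx\ge c\,\varepsilon^n ,
\end{equation}
where $c>0$ depends only on $n$, $r$, $P_m$ and, if $r>n/m$, on $R$.
\end{proposition}

\begin{proof}
Fix $t$ so large that \eqref{e4.1} holds and that $M=2t$ satisfies the last condition in \eqref{e3.2}. If $r>n/m$ we also require $M\ge1/R$.
Apply Lemma \ref{le2.3} to
\[
d\mu=|f|^pdx,\qquad\mathcal B=\{pt\omega:\ |\omega-\omega_0|\le\varepsilon\}.
\]
We obtain points $y_j=pk_j$ with $|k_j|\le M$, and disjoint convex bodies $E_j$ satisfying \eqref{e2.4}.
Let $w_j$ be the width of $E_j$. By \eqref{e2.5} and \eqref{e2.6},
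\begin{equation}\label{e4.3}
\sum_jw_j^{-n}\ge c\,(\varepsilon M)^n .
\end{equation}

Let $\nu_j$ be a unit normal to two hyperplanes at distance $w_j$ enclosing $E_j$, and let $b_j$ be the value of $\nu_j\cdot x$ at the barycentre of $E_j$.
Then $|\nu_j\cdot x-b_j|\le(1+T)w_j$ on $(1+T)E_j$. By \eqref{e2.4},
\[
\mu_{y_j}\{|\nu_j\cdot x-b_j|>(1+T)w_j\}\le\tfrac12e^{-T/C_0}\mu_{y_j}(\R^n),\qquad T\ge0 .
\]
Put $\rho_j=\min\big(M,(4C_0w_j)^{-1}\big)$. Then $p\rho_jw_j\le(2C_0)^{-1}$, and integrating the last inequality in $T$ gives
\begin{equation}\label{e4.4}
\big\|e^{k_j\cdot x+\rho_j|\nu_j\cdot x-b_j|}f\big\|_p\le C\|e^{k_j\cdot x}f\|_p .
\end{equation}
If $r>n/m$ and $\rho_j<1/R$, we replace $\rho_j$ by $1/R$ and $b_j$ by $0$. Inequality \eqref{e4.4} remains true, because $f$ is supported in
$\{|x|\le R\}$. In all cases we now have
\begin{equation}\label{e4.5}
\min\big(M,(4C_0w_j)^{-1}\big)\le\rho_j\le M,\qquad\rho_j^{mr}\ge c\,\rho_j^n .
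\end{equation}

By \eqref{e2.4} with $T=0$ and by \eqref{e4.1}, the set $E_j\cap G$ carries at least a quarter of the mass of $\mu_{y_j}$.
We use in turn this fact, the inequality $|f|\le|Vu|$ with H\"older's inequality, Theorem \ref{th3.2} and \eqref{e4.4}:
\begin{align*}
\|e^{k_j\cdot x}f\|_p&\le4^{1/p}\|e^{k_j\cdot x}f\|_{L^p(E_j\cap G)}\\
&\le4^{1/p}\|V\|_{L^r(E_j\cap G)}\|e^{k_j\cdot x}u\|_{p'}\\
&\le C\|V\|_{L^r(E_j\cap G)}M^{n/r}\rho_j^{-m}\|e^{k_j\cdot x}f\|_p .
\end{align*}
The norm on the left is finite and nonzero. Hence, by \eqref{e4.5},
\[
\int_{E_j\cap G}|V|^r\,dx\ge cM^{-n}\rho_j^{mr}\ge c\,\min\big(1,(Mw_j)^{-n}\big).
\]
If $Mw_j\le1$ for some $j$, this already gives \eqref{e4.2}. Otherwise we sum over $j$. The sets $E_j$ are disjoint, so \eqref{e4.2}
follows from \eqref{e4.3}.
\end{proof}

We first apply the proposition to functions of compact support.

\begin{theorem}\label{th4.2}
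Let $V\in L^r_\loc(\R^n)$. Let $u\in L^{p'}(\R^n)$ have compact support and satisfy $P(D)u\in L^p(\R^n)$. If \eqref{e1.1} holds almost
everywhere in an open half-space $H$, then $u=0$ in $H$. Consequently, for every such $u$,
\[
\ch\supp u=\ch\supp\,(P(D)+V)u .
\]
\end{theorem}

\begin{proof}
Write $H=\{x\cdot\omega_0>a\}$ with $|\omega_0|=1$, and put $f=P(D)u$. By Proposition \ref{prop2.2}(i) it is enough to show that $f=0$ in $H$.
Suppose that this is false. Let $K=\ch\supp f$ and $h(\omega)=\max_{x\in K}x\cdot\omega$, so that $h(\omega_0)>a$.
For $\delta>0$ put
\[
G_\delta=\{x\in K:\ x\cdot\omega>h(\omega)-\delta\ \text{ for some }\omega\text{ with }|\omega-\omega_0|\le\varepsilon\}.
\]
Since $K$ is compact and $h$ is continuous, we can fix $\varepsilon\in(0,1/2]$ so that $G_\delta\subset H$ for all small $\delta$.

We check \eqref{e4.1} for $G=G_\delta$. The function
\[
\omega\mapsto\int_{\{x\cdot\omega>h(\omega)-\delta/2\}}|f|^p\,dx
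\]
is positive, and it is lower semicontinuous by Fatou's lemma. So it has a positive lower bound $\gamma$ on $\{|\omega-\omega_0|\le\varepsilon\}$.
For these $\omega$,
\[
\int_{\R^n}e^{pt\omega\cdot x}|f|^p\,dx\ge\gamma\,e^{pt(h(\omega)-\delta/2)},\qquad
\int_{\R^n\setminus G_\delta}e^{pt\omega\cdot x}|f|^p\,dx\le e^{pt(h(\omega)-\delta)}\|f\|_p^p .
\]
This gives \eqref{e4.1} for large $t$. By Proposition \ref{prop4.1}, $\int_{G_\delta}|V|^r\ge c\varepsilon^n$ with $c$ independent of $\delta$.

On the other hand every point of $G_\delta$ lies in $K$ within distance $2\delta$ of $\partial K$. The boundary of a convex set has measure zero,
so $|G_\delta|\to0$ as $\delta\to0$. This contradicts $V\in L^r(K)$. The last assertion follows by applying the first to all open
half-spaces that do not meet $\supp(P(D)+V)u$.
\end{proof}

The local theorem follows by inserting a cutoff function.

\begin{theorem}\label{th4.3}
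Let $\Omega\subset\R^n$ be open, let $V\in L^r_\loc(\Omega)$, and let $u$ be a solution of \eqref{e1.1} in $\Omega$.
\begin{itemize}
\item[(i)] If $|\omega_0|=1$ and $\{x\in\supp u:\ x\cdot\omega_0\ge a\}$ is a compact subset of $\Omega$, then $u=0$ in $\Omega\cap\{x\cdot\omega_0>a\}$.
\item[(ii)] Let $\varphi\in C^2(\Omega)$ be real, $\varphi(x_0)=0$, $\nabla\varphi(x_0)\ne0$, and let $\varphi''(x_0)$ be positive definite on
$\nabla\varphi(x_0)^\perp$. If $u=0$ in $\{\varphi>0\}$ near $x_0$, then $u=0$ near $x_0$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the compact set in the statement, and put $v=\chi u$. By \eqref{e2.3},
$P(D)v\in L^p$. Each point of $H=\{x\cdot\omega_0>a\}$ has a neighbourhood in which either $v=u$ or $v=0$. Thus $|P(D)v|\le|Vv|$ in $H$,
where $V$ may be replaced by zero outside $\supp\chi$. Theorem \ref{th4.2} gives $v=0$ in $H$, and $v=u$ in $\Omega\cap H$.

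(ii) Take orthogonal coordinates in which $x_0=0$ and $\nabla\varphi(x_0)$ points along the positive $x_n$ axis. In a small ball $B$ about the
origin, $\supp u\subset\{x_n\le-c|x'|^2\}$. For small $\delta>0$ the set $\{x\in B\cap\supp u:\ x_n\ge-\delta\}$ is therefore compact in $B$.
Apply (i) in $B$.
\end{proof}

At the critical exponent the constant in \eqref{e4.2} does not involve the size of the support. This gives a theorem at infinity.

\begin{theorem}\label{th4.4}
Let $m<n$, $r=n/m$ and $V\in L^{n/m}(\R^n)$. If $u\in L^{p'}_\se$ is a solution of \eqref{e1.1} in $\R^n$, then $u=0$.
\end{theorem}

\begin{proof}
By H\"older's inequality $f=P(D)u\in L^p_\se$. Suppose that $\supp f$ is unbounded. Choose $x_j\in\supp f$ with $|x_j|\to\infty$ and
$x_j/|x_j|\to\omega_0$. Given $L>0$, fix $j$ so large that
\[
\omega\cdot x\ge\tfrac32L+1\qquad\text{whenever }|x-x_j|\le1,\ |\omega-\omega_0|\le\tfrac12 .
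\]
For the same $\omega$ we have $\omega\cdot x\le\frac32L$ on $\{|x|\le L\}$. Hence \eqref{e4.1} holds for large $t$, with $\varepsilon=1/2$ and $G=\{|x|>L\}$.
Proposition \ref{prop4.1} gives $\int_{|x|>L}|V|^{n/m}\ge c$ for all $L$, which is impossible.

So $f$ has compact support. Since $\widehat f/P=\widehat u$ is entire, $u$ has compact support by Proposition \ref{prop2.2}(i).
Now Theorem \ref{th4.2} gives $u=0$.
\end{proof}

\begin{remark}
Herbst and Skibsted \cite{HS} excluded superexponentially decaying eigenfunctions of higher order elliptic operators
under pointwise conditions on the potential. Theorem \ref{th4.4}, applied to $P-\lambda$, does so for every $V\in L^{n/m}(\R^n)$ and every $\lambda\in\C$.
\end{remark}

\section{Optimality of the exponent}\label{sec5}

The idea of the counterexample is that, below the critical exponent, a point source can be produced by a potential of arbitrarily small norm.
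We use finitely many such sources in each of a sequence of shells to cancel the solution outside that shell. Iterative constructions of this kind
were used for the Laplacian in \cite{KN, KT}.

The fundamental solution of a higher order operator may change sign. We therefore need a smoothed source whose field does not vanish on it.
The second case of the next lemma will be used in Section \ref{sec6}.

\begin{lemma}\label{le5.1}
Let $S$ be a real even polynomial of degree $d\ge2$. Assume that either
\begin{itemize}
\item[(a)] $S$ is homogeneous, positive away from the origin, and $d<n$, or
\item[(b)] $S(\xi)\ge c(1+|\xi|)^d$ on $\R^n$.
\end{itemize}
Then there are $\sigma>0$ and a real $U\in C^\infty(\R^n)$ such that
\[
\supp S(D)U\subset\{|x|<\sigma\},\qquad\int S(D)U\,dx>0,\qquad U\ge\tfrac12\ \text{ on }\{|x|\le\sigma\}.
\]
Moreover $U\in L^{2n/(n-d)}$ in case {\rm (a)}, and $U\in H^s$ for all $s$ in case {\rm (b)}.
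\end{lemma}

\begin{proof}
Let $\mathcal H$ be the completion of the real functions in $C_c^\infty(\R^n)$ for the inner product $a(v,w)=\int S(D)v\cdot w\,dx$.
It is the real space $\dot H^{d/2}\subset L^{2n/(n-d)}$ in case (a), and the real space $H^{d/2}$ in case (b). Let $B$ be the unit ball, and let $U_0$ be the element of
least norm among the $v\in\mathcal H$ equal to $1$ on $B$. Then $a(U_0,v)=0$ for all $v\in\mathcal H$ that vanish on $B$.
So $S(D)U_0$ is supported in $\overline B$. If $\chi\in C_c^\infty$ is real and equals $1$ near $\overline B$, then
\[
\langle S(D)U_0,\chi\rangle=a(U_0,\chi)=a(U_0,U_0)>0 .
\]
The function $U_0-\chi$ belongs to $H^{d/2}_\loc$ and vanishes on $B$. Outside $B$ it is thus a weak solution of a Dirichlet problem for the strongly
elliptic operator $S(D)$, with zero boundary data and smooth right side. Such solutions are smooth up to the boundary \cite[Section 9]{Ag}.
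Hence $U_0$ is continuous on $\R^n$, and $U_0\ge1/2$ on $\{|x|\le1+2\delta\}$ for some $\delta>0$. Take $\sigma=1+\delta$ and $U=U_0*\eta$, where
$\eta\ge0$ is a mollifier supported in $\{|x|<\delta\}$.
\end{proof}

\begin{theorem}\label{th5.2}
Let $P$ be a real homogeneous elliptic polynomial of degree $m<n$. There are real functions $u$ and $V$, supported in $\{|x|\le2\}$, such that
\[
0\ne u\in C_c^\infty(\R^n),\qquad(P(D)+V)u=0,\qquad V\in L^s(\R^n)\ \text{ for all }1\le s<n/m .
\]
\end{theorem}

\begin{proof}
We may assume that $P>0$ away from the origin; then $m$ is even. Let $\Phi$ be the fundamental solution of $P(D)$ that is homogeneous of degree $m-n$.
It is real and smooth away from the origin. A tempered solution of $P(D)v=0$ is a polynomial. Hence $v=\Phi*P(D)v$ whenever
$P(D)v\in C_c^\infty$ and $v$ either tends to zero at infinity or lies in $L^{2n/(n-m)}$.
By Lemma \ref{le5.1} and scaling there are a real $\psi\in C_c^\infty(\{|x|<1\})$ and $c_0>0$ such that
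\begin{equation}\label{e5.1}
\int\psi\,dx=1,\qquad\Psi:=\Phi*\psi\ge c_0\ \text{ on }\{|x|\le1\}.
\end{equation}
For $j\ge1$ put
\[
R_j=2-\frac1j,\quad d_j=R_{j+1}-R_j,\quad A_j=\theta^{j-1}\|\Psi\|_\infty,\quad
\ell_j=c_1d_j^{\,n+1},\quad\varepsilon_j=c_2e^{-\sqrt j}.
\]
Here $\theta\in(0,1/2]$ is fixed so that $\sum_{j\ge2}A_j\le c_0/2$. The small constants $c_1$ and $c_2$ will be chosen below, in this order. From the start we require
$\sqrt n\,\ell_j\le d_j/12$ and $\varepsilon_j\le\ell_j/4$ for all $j$.

\medskip\noindent
{\it The construction.} We define real functions $g_j\in C_c^\infty(\{|x|<R_j\})$ such that $u_j=\Phi*g_j$ satisfies
\begin{equation}\label{e5.2}
|u_j|\le A_j\quad\text{on }\{|x|\ge R_j\}.
\end{equation}
Start with $g_1=\psi$, and suppose that $g_j$ is given. Let $\chi_j$ be a smooth real function that vanishes for $|x|\le R_j+d_j/3$, equals $1$ for
$|x|\ge R_j+2d_j/3$, and satisfies $|\partial^\alpha\chi_j|\le C_\alpha d_j^{-|\alpha|}$. The function $h_j=P(D)(\chi_ju_j)$ is supported in the middle third
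of the shell $\Sigma_j=\{R_j<|x|<R_{j+1}\}$. Since $P(D)u_j=0$ for $|x|>R_j$, interior estimates and \eqref{e5.2} give
\begin{equation}\label{e5.3}
\|h_j\|_1\le Cd_j^{-m}A_j .
\end{equation}
Also $\Phi*h_j=\chi_ju_j$.

Divide $\R^n$ into a grid of cubes $Q$ of side $\ell_j$, with centres $x_Q$, and put $c_Q=\int_Qh_j$. At most $C\ell_j^{-n}$ cubes meet $\supp h_j$, and they
lie at distance at least $d_j/4$ from the complement of $\Sigma_j$. Let $\mathcal Q_j$ be the set of cubes with $|c_Q|\ge\ell_j^{n+1}A_j$, and define
\[
\widetilde h_j(x)=\sum_{Q\in\mathcal Q_j}c_Q\,\varepsilon_j^{-n}\psi\Big(\frac{x-x_Q}{\varepsilon_j}\Big),\qquad
w_j(x)=\Phi*\widetilde h_j(x)=\sum_{Q\in\mathcal Q_j}c_Q\,\varepsilon_j^{m-n}\Psi\Big(\frac{x-x_Q}{\varepsilon_j}\Big).
\]
Let $x\notin\Sigma_j$. On each cube meeting $\supp h_j$, the function $\Phi(x-\cdot)$ is bounded by $Cd_j^{m-n}$ and differs from its value at the centre by at most
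$C\ell_jd_j^{m-n-1}$. Using $\int\psi=1$ and \eqref{e5.3}, and estimating the discarded cubes separately, we get
\[
|w_j(x)-\chi_j(x)u_j(x)|\le C\ell_jd_j^{m-n-1}\|h_j\|_1+C\ell_j^{-n}\,\ell_j^{n+1}A_j\,d_j^{m-n}\le Cc_1A_j .
\]
Choose $c_1$ so that the right side is at most $A_{j+1}=\theta A_j$. Put $g_{j+1}=g_j-\widetilde h_j$, so that $u_{j+1}=u_j-w_j$.
Then \eqref{e5.2} holds for $j+1$, and
\begin{equation}\label{e5.4}
|w_j|\le A_{j+1}\quad\text{on }\{|x|\le R_j\}.
\end{equation}

\medskip\noindent
{\it The limit.} By \eqref{e5.3}, $\|\partial^\alpha\widetilde h_j\|_\infty\le C_\alpha\varepsilon_j^{-n-|\alpha|}d_j^{-m}A_j$. This is summable in $j$ for each $\alpha$,
since $A_j$ decays geometrically. So $g_j$ converges in $C_c^\infty$ to a function $g$, and $u=\Phi*g=\lim u_j$ is smooth.
By \eqref{e5.2}, $u=0$ for $|x|\ge2$. By \eqref{e5.1} and \eqref{e5.4}, $u\ge c_0/2$ on the unit ball.

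\medskip\noindent
{\it The potential.} The function $g=P(D)u$ vanishes outside the unit ball and the balls $B_Q=\{|x-x_Q|<\varepsilon_j\}$, $Q\in\mathcal Q_j$, $j\ge1$.
All these balls are disjoint. Fix $Q\in\mathcal Q_j$, and on $B_Q$ write
\[
u=u_j-w_j-\sum_{l>j}w_l .
\]
By \eqref{e5.2} and \eqref{e5.4}, the first and last terms together are at most $2A_j$ in modulus. The terms of $w_j$ that come from cubes other than $Q$ have their sources at distance at least
$\ell_j/2$ from $B_Q$. By \eqref{e5.3} they contribute at most $C\ell_j^{m-n}d_j^{-m}A_j$. By \eqref{e5.1}, the term of $w_j$ that comes from $Q$ has modulus at least
\[
c_0|c_Q|\varepsilon_j^{m-n}\ge c_0\ell_j^{n+1}\varepsilon_j^{m-n}A_j .
\]
The numbers $1/\ell_j$ and $1/d_j$ grow polynomially in $j$, and $m<n$. So we can choose $c_2$ such that, for all $j$, this term is at least twice the sum of the others.
Then on $B_Q$
\[
|u|\ge\tfrac12c_0|c_Q|\varepsilon_j^{m-n},\qquad|g|\le C|c_Q|\varepsilon_j^{-n}\le C\varepsilon_j^{-m}|u| .
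\]
Put $V=-g/u$ on the unit ball and on the balls $B_Q$, and $V=0$ elsewhere. Then $(P(D)+V)u=0$, and for $s<n/m$
\[
\int|V|^s\,dx\le C+C\sum_j\ell_j^{-n}\varepsilon_j^{\,n-ms}<\infty .\qedhere
\]
\end{proof}

\section{Applications}\label{sec6}

We give two consequences for operators $P(D)+V$ whose potentials are neither bounded nor small.

\subsection{Positive eigenvalues}

In this subsection $P$ is homogeneous and positive on $\R^n\setminus\{0\}$. If $r$ is admissible and $V\in L^r(\R^n)$ is real, then $P(D)+V$ is defined as a self-adjoint operator
by its quadratic form on $H^{m/2}(\R^n)$. We say that $P$ is a {\it power} if $P=Q^l$ for some polynomial $Q$ and some $l\ge2$.

\begin{theorem}\label{th6.1}
Let $\lambda>0$ and let $r$ be admissible.
\begin{itemize}
\item[(i)] Suppose that $P$ is not a power. Let $V\in L^r(\R^n)$ have compact support, or let $m<n$, $r=n/m$ and $V\in L^{n/m}_\se$.
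Then $(P(D)+V)u=\lambda u$ has no nonzero solution $u\in H^{m/2}(\R^n)$.
\item[(ii)] If $P$ is a power, then $\lambda$ is an eigenvalue of $P(D)+V$ for some real $V\in C_c^\infty(\R^n)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) We first check that $P-\lambda$ is irreducible over $\C$. Over a field containing $\C$, the polynomial $t^m-a$ is irreducible unless $a$ is an $l$-th power for some prime
$l$ dividing $m$ \cite[Chapter VI, Theorem 9.1]{Lg}. Apply this to the field $\C(\xi_1,\ldots,\xi_n)$ and $a=P/\lambda$. It follows that $\lambda t^m-P(\xi)$ is irreducible,
and hence so is $P-\lambda$. By Euler's identity $\nabla P\ne0$ on $Z=\{\zeta\in\C^n:P(\zeta)=\lambda\}$. Thus $Z$ is a smooth irreducible hypersurface, and so a connected complex manifold.

Let $u\in H^{m/2}$ be a solution. Then $u\in L^{p'}$ and $f=-Vu\in L^p_\se$, and $(P-\lambda)\widehat u=\widehat f$. The function $1/(P-\lambda)$ is not square integrable near any point of
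$Z\cap\R^n$. Since $\widehat u\in L^2$, the entire function $\widehat f$ vanishes on $Z\cap\R^n$. Near a real point, $Z$ is the graph of a holomorphic function that is real for real arguments.
So $\widehat f$ vanishes on an open subset of $Z$, and therefore on all of $Z$. Consequently $\widehat f/(P-\lambda)$ is entire.

If $V$ has compact support, then so does $u$ by Proposition \ref{prop2.2}(i), and Theorem \ref{th4.2} for $P-\lambda$ gives $u=0$.
In the other case $u\in L^{p'}_\se$ by Theorem \ref{th3.2}, and Theorem \ref{th4.4} gives $u=0$.

(ii) Let $P=Q^l$. Then $Q$ is homogeneous, and $Q/|Q|$ is a constant root of unity on the connected set $\R^n\setminus\{0\}$. So we may assume that $Q>0$ there. We have
\[
P-\lambda=(Q-\lambda^{1/l})S,\qquad S=\sum_{i=0}^{l-1}\lambda^{(l-1-i)/l}Q^i ,
\]
and $S$ satisfies condition (b) of Lemma \ref{le5.1}. Let $U$ be the function given by that lemma. Then $(P(D)-\lambda)U$ is supported in $\{|x|<\sigma\}$, where $U\ge1/2$.
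Hence $V=-(P(D)-\lambda)U/U$, extended by zero, is a real function in $C_c^\infty$, and $U$ is an eigenfunction.
\end{proof}

\begin{remark}
For bounded compactly supported $V$, part (i) follows from H\"ormander's version of Rellich's theorem \cite{H2} together with \cite{Ni}, and the division argument above is the classical one.
What is new in (i) is the class of potentials. Examples as in (ii) for powers of the Laplacian appear in \cite{FSWY}.
The exponent in (i) is optimal when $m<n$. Indeed, adding the constant $\lambda$ on $\{|x|\le2\}$ to the potential of Theorem \ref{th5.2} produces a solution $u\in C_c^\infty$ of $(P(D)+V)u=\lambda u$.
\end{remark}

\subsection{Sobolev inequalities and solvability for large potentials}

We return to an arbitrary elliptic polynomial $P$ and allow $V$ to be complex.

\begin{theorem}\label{th6.3}
Let $r$ be admissible, let $\Omega\subset\R^n$ be bounded and open, and let $V\in L^r(\Omega)$. There is a constant $C$, depending on $P$, $r$, $\Omega$ and $V$, such that
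\begin{equation}\label{e6.1}
\|u\|_{p'}\le C\|(P(D)+V)u\|_p,\qquad u\in C_c^\infty(\Omega).
\end{equation}
Moreover, for every $f\in L^p(\Omega)$ the equation $(P(D)+V)u=f$ has a solution $u\in L^{p'}(\Omega)$.
\end{theorem}

\begin{proof}
Extend $V$ by zero. If \eqref{e6.1} fails, there are $u_j\in C_c^\infty(\Omega)$ with $\|u_j\|_{p'}=1$ and $(P(D)+V)u_j\to0$ in $L^p$. Then $P(D)u_j$ is bounded in $L^p$.
By \eqref{e3.3} with $k=0$, the sequence $u_j$ is bounded in $H^{m/2}$. After passing to a subsequence, it converges in $L^2$ to a function $u\in L^{p'}$ supported in $\overline\Omega$.
Writing $V$ as a bounded function plus a function of small $L^r$ norm, we see that $Vu_j\to Vu$ in $L^p$. Hence $P(D)u_j\to-Vu$ in $L^p$, and by \eqref{e3.1} the sequence $u_j$ converges in $L^{p'}$.
Thus $\|u\|_{p'}=1$ and $(P(D)+V)u=0$ in $\R^n$. This contradicts Theorem \ref{th4.2}.

Now apply \eqref{e6.1} to the transpose $P(-D)+V$. The map $(P(-D)+V)\phi\mapsto\int f\phi\,dx$, $\phi\in C_c^\infty(\Omega)$, is then well defined and bounded for the $L^p$ norm.
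By the Hahn--Banach theorem it is represented by some $u\in L^{p'}(\Omega)$, and this $u$ is the required solution.
\end{proof}

\end{document}
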